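# Valence-bond-solid order in the SU(N) Heisenberg antiferromagnet on the honeycomb lattice

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all large $N$, the ground state of the nearest-neighbour SU($N$) antiferromagnet on the honeycomb lattice spontaneously breaks translation symmetry with the threefold Kekulé pattern, while SU($N$) remains unbroken. This confirms, for this lattice, a prediction of Read and Sachdev from 1989–90. We start from the idea of Björnberg and Ryan that chessboard estimates and loop counting make the random loops of the model small. Small loops allow us to define a height function, and we prove that it has bounded variance.

## 1. Introduction

### 1.1 The result

Let $\mathbb T$ be the triangular lattice generated by unit vectors $u_1,u_2,u_3$ with $u_1+u_2+u_3=0$. The sites of the honeycomb lattice are the triangles of $\mathbb T$, and an edge joins two triangles that share a side. The up and down triangles form the sublattices $\mathsf A$ and $\mathsf B$. Each site carries $\mathbb C^N$, with matrix units $E^{ab}$, and

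$$H=-\sum_e Q_e,\qquad Q_{xy}=\frac1N\sum_{a,b=1}^N E^{ab}_xE^{ab}_y .$$

An element $g\in\mathrm{SU}(N)$ acts by $g$ on $\mathsf A$ and by $\bar g$ on $\mathsf B$, and $Q_e$ is the projection onto the singlet. For $N=2S+1$, the model is unitarily equivalent to the spin-$S$ model whose interaction is minus the projection onto total spin zero.

A *torus ground state* is a weak-$*$ limit, along a sequence of even $L\to\infty$, of the zero-temperature Gibbs states on the tori $\mathbb R^2/L\mathbb T$. Such states exist by compactness and are invariant under all lattice symmetries.

Let $\tau_p$ denote translation by $p\in\mathbb T$. Let $\chi$ be the character of $\mathbb T$ with $\chi(u_1)=\chi(u_2)=\chi(u_3)=e^{2\pi i/3}$. Its kernel $\mathbb K$ is the $\sqrt3\times\sqrt3$, or Kekulé, sublattice. Put

$$\mathsf M_n(O)=n^{-2}\sum_{p=ku_1+lu_2,\ 0\le k,l<n}\chi(p)\,\tau_pO .$$

**Theorem.** There is $N_0$ such that, for $N\ge N_0$, every torus ground state has the form $\omega=\frac13(\omega_0+\omega_1+\omega_2)$. Here the $\omega_k$ are mutually disjoint infinite-volume ground states, and the following hold.

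1. Each $\omega_k$ is $\mathbb K$-invariant, and translation by $u_1$ permutes the three states cyclically.
2. Each $\omega_k$ is SU($N$)-invariant. There are $C,c>0$ with $|\omega_k(A_xB_y)|\le C\|A\|\|B\|e^{-c|x-y|}$ for all traceless matrices $A,B$.
3. For every $\delta>0$ there is a local SU($N$)-invariant operator $O$ with $\|O\|\le1$ and
$$\liminf_{n\to\infty}\omega\big(\mathsf M_n(O)^*\mathsf M_n(O)\big)\ge1-\delta .$$

### 1.2 Previous work

Building on Haldane [Ha], Read and Sachdev [RS] predicted that the non-magnetic phase of this model is a valence-bond solid, fourfold degenerate on the square lattice and threefold degenerate on the honeycomb lattice. Monte Carlo simulations find this order for $N\ge5$ on both lattices [HKT, BMK].

The best rigorous results were these.

- **One dimension.** Aizenman and Nachtergaele [AN] proved a dichotomy between dimerization and slow decay of correlations. Dimerization was proved for $N\ge17$ in [NU] and for all $N\ge3$ in [ADW]. It was extended to O($N$) chains with large $N$ in [BMNU, BR2].
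- **Higher dimensions.** Björnberg and Ryan [BR1] proved exponential decay of spin correlations on $\mathbb Z^d$ for large $N$. This excludes Néel order, but does not distinguish a crystal from a symmetric spin liquid.
- **Related models.** Giuliani and Lieb [GL] proved columnar order in quantum dimer models with an explicit attraction between parallel dimers.

To my knowledge, breaking of lattice symmetry had not been proved for $H$ on any lattice of dimension at least two. The obstacle is that all dimer coverings are degenerate at $N=\infty$. The degeneracy is lifted by a quantum dimer model with no small parameter, so there is no reference configuration for a Peierls argument.

### 1.3 Method and scope

Section 3 adapts the argument of [BR1] to show that loops are small. Section 4 uses this to build a height function $h$ with increments in $\mathbb Z-\frac13$. Section 5 proves reflection positivity in all three mirror directions, together with a form of Gaussian domination [DLS] for arbitrary local functions of the spins. Section 6 deduces that $h$ has bounded variance. Section 7 turns this into symmetry breaking, in the spirit of [AGL].

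The argument uses two non-orthogonal families of mirrors, so it does not cover the square lattice. I do not prove that the $\omega_k$ are pure or gapped, or that $O$ can be taken to be a single bond energy. I also do not decide between the columnar and plaquette forms of Kekulé order.

Constants $C,c$ may depend on $N$ unless they are called *absolute*. For random variables, $\|\cdot\|$ is the $L^2$ norm.

## 2. A transfer-operator bound

A *mirror* is a line $p+\mathbb Ru_i$ with $p\in\mathbb T$. Reflection in it is a symmetry of $H$ that exchanges $\mathsf A$ and $\mathsf B$. The edges crossing a mirror are its *rungs*. The sites between two consecutive parallel mirrors form a *slab*.

In each of the three directions, our torus is a cyclic stack of $L$ slabs with $L$ rungs per mirror. The stack closes with a twist, so the usual reflection positivity [FILS] is unavailable. The difficulty of using all three directions on one torus is noted in [FL].

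For mirrors parallel to $u_1$, define the *straight torus* by the periods $Lu_1$ and $\frac L2(u_2-u_3)$, and similarly for the other directions. Deleting the rungs of one mirror, the *seam*, turns both tori into the same cylinder. Since $0\le Q_e\le1$, the partition functions at inverse temperature $\beta$ satisfy

$$Z_{\rm str}\le e^{\beta L}Z. \tag{2.1}$$

**Insertions.** An *elementary insertion* is a list of real single-site matrices $A_1,\dots,A_k$ at times $t_1\le\dots\le t_k$ on the circle of length $\beta$. Its expectation is

$$Z^{-1}\operatorname{Tr}\big(e^{-t_1H}A_1e^{-(t_2-t_1)H}\cdots A_ke^{-(\beta-t_k)H}\big).$$

An *insertion* $X$ is a real linear combination, or integral, of elementary ones. Insertions are multiplied by merging the lists in time order. We write $A(t)$ for a real local operator $A$ inserted at time $t$.

Let $\|X\|_*$ be the infimum, over expansions of $X$ into elementary insertions, of the total of $|\text{coefficient}|\prod_i\|A_i\|$. This norm is submultiplicative, and $\|Q_e\|_*\le N$. Hölder's inequality for traces gives, on either torus,

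$$|\langle X\rangle|\le\|X\|_*. \tag{2.2}$$

**Transfer operators.** Fix a direction and apply the Dyson expansion to the rung terms. Each mirror then carries a finite set $\eta$ of points $(e,t,a,b)$. Such a point has weight $dt/N$ and inserts $E^{ab}$ at both ends of $e$ at time $t$. Let $\nu$ be the resulting finite measure on the sets $\eta$.

For an insertion $X$ in slab $i$, let $\mathcal T_i^X(\eta,\eta')$ be the trace over that slab, using its internal Hamiltonian, with $X$ and the matrices from its two mirrors inserted. This is a bounded real kernel, so it defines a Hilbert–Schmidt operator between the spaces $L^2(\nu)$ of the two mirrors. Moreover

$$Z\Big\langle\prod_iX_i\Big\rangle=\operatorname{Tr}\prod_{i=1}^L\mathcal T_i^{X_i}.$$

**Lemma 2.1.** For bounded operators $\kappa_i$ on the mirror spaces,

$$\Big|\operatorname{Tr}\prod_{i=1}^L\mathcal T_i^{X_i}\kappa_i\Big|\le e^{\beta L}Z\prod_i\|X_i\|_*\|\kappa_i\| .$$

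*Proof.* By Hölder's inequality for Schatten norms, the left side is at most $\prod_i\|\mathcal T_i^{X_i}\|_L\|\kappa_i\|$. The adjoint of $\mathcal T=\mathcal T_i^{X_i}$ is the kernel of the reflected slab. Hence $\|\mathcal T\|_L^L=\operatorname{Tr}(\mathcal T^*\mathcal T)^{L/2}$ is the trace on the straight torus with $L$ reflected copies of $X_i$ inserted. By (2.2) and (2.1), it is at most $\|X_i\|_*^Le^{\beta L}Z$. ∎

## 3. Loops are small

### 3.1 The loop representation

Expanding all terms of $H$ gives the representation of [AN, Ue]:

$$Z=\int N^{\ell(\xi)-|\xi|}\,d\xi .$$

Here $\xi$ is a finite set of *links* $(e,t)$. The measure $d\xi$ is Lebesgue measure on finite sets, which has mass $e^s$ on one edge over a time $s$. The links cut the time circle above each site into *segments*. A link on $xy$ joins the two segments just below it, and also the two just above it. This produces $\ell(\xi)$ loops.

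Give the loops independent uniform colours in $\{1,\dots,N\}$, and let $\sigma_x(t)$ be the colour at $(x,t)$. A *cylinder function* is a function of finitely many $\sigma_x(t)$. Its expectation equals that of the corresponding insertion of diagonal matrices.

Set $R=\frac1{14}\log N$ and fix a torus ground state $\omega$. It is a limit of Gibbs states with $L\to\infty$ and $\beta=3Rn$, where $n=n(L)\ge2L\log N$ is even and sufficiently large.

Adding a link changes $\ell$ by at most one, so it never increases the weight. The law of the links in a bounded window therefore has density at most $1$ with respect to $d\xi$. Passing to a subsequence, the probabilities of all local link events converge. Call the limit $\mathbb P$. It is invariant under lattice symmetries and time translations.

### 3.2 A chessboard bound

For a time interval $I$ of length $3R$, call $(x,I)$ *bad* if either of the following holds:

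- two different edges at $x$ carry links during $I$;
- there is no link at $x$ in the first third of $I$, or none in the last third.

**Lemma 3.1.** Let $I_i=[3Ri,3R(i+1))$, and suppose $\alpha:=R/2-1>0$. For every finite set $\Gamma$ of pairs $(x,I_i)$,

$$\mathbb P(\text{all pairs in }\Gamma\text{ are bad})\le e^{-\alpha|\Gamma|}.$$

*Proof.* We work on the torus. For a set $S$ of sites, let $\partial S$ be its edge boundary and put

$$q(S)=n^{-1}\log\mathbb P_L\big((x,I_i)\text{ is bad for all }x\in S\text{ and all }i\big).$$

*Step 1: reflection in time.* Restrict the expansion of $e^{-3RH}$ to configurations in which all sites of $S$ are bad. This gives a symmetric matrix, since badness is invariant under time reversal. Hölder's inequality for a product of $n$ such matrices gives

$$\mathbb P_L\big((x,I_i)\text{ is bad for all }i\text{ and }x\in S_i\big)\le\exp\sum_iq(S_i). \tag{3.1}$$

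We shall show that for every $K>0$ there is $C_K$ such that, for all $S$ and $L$,

$$q(S)\le-\alpha|S|+K|\partial S|+C_KL. \tag{3.2}$$

*Step 2: loop counting gives (3.2) with $K=9R$.* Consider the graph induced on $S$. Call a segment a *switch* if the links at its two ends lie on different edges, and let $s_x$ be the number of switches at $x$.

There are $2|\xi|$ segments, and at most $|S|$ loops without links. Every other loop has an even number of segments, and has at least four if it contains a switch. Therefore

$$\ell(\xi)-|\xi|\le|S|-\tfrac14\sum_xs_x .$$

If all three neighbours of $x$ are in $S$, let $g_x$ be $N^{-s_x/4}$ times the indicator that every $(x,I_i)$ is bad. Otherwise let $g_x=1$. The links of each edge are variables of exactly two of these functions. Repeated Cauchy–Schwarz (Finner's inequality [Fi]) gives $\int\prod_xg_x\,d\xi\le\prod_x\|g_x\|_2$, with each norm taken over the edges at $x$.

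In the second case $\|g_x\|_2^2\le e^{3\beta}$. In the first case, treating the two kinds of badness separately in each interval,

$$\|g_x\|_2^2\le\big(N^{-1/2}e^{9R}+6e^{2R}\big)^n=(7e^{2R})^n .$$

Deleting the links on $\partial S$ costs at most a factor $e^{\beta|\partial S|}$. Also $Z\ge Z_SZ_{S^c}$ for the partition functions of the induced graphs. Finally $Z_S\ge e^{\beta(|S|-|\partial S|)/2}$, by using a trial state with singlets on the edges of a perfect matching that lie inside $S$. Combining these bounds,

$$q(S)\le|S|\big(R+\tfrac12\log7-\tfrac32R\big)+9R|\partial S|+n^{-1}|S|\log N .$$

Since $|S|\le2L^2$ and $\frac12\log7<1$, this gives (3.2) with $K=9R$.

*Step 3: from $K$ to $2K/3$.* Choose a mirror direction whose rungs contain at least a third of $\partial S$. Let $S_i$ be the part of $S$ in slab $i$. Expand the kernel of slab $i$ in links, include in it the indicator that $S_i$ is bad at all times, and apply Hölder's inequality as in Lemma 2.1. This replaces $S$ by $L$ reflected copies of $S_i$ on the straight torus.

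Discard the two copies next to the seam and delete the links on the seam. The remaining set $S_i'$ can be viewed in the original torus, and we obtain

$$q(S)\le L^{-1}\sum_iq(S_i')+3RL .$$

Here

$$L^{-1}\sum_i|S_i'|\ge|S|-4L,\qquad L^{-1}\sum_i|\partial S_i'|\le\tfrac23|\partial S|+2L .$$

The second inequality holds because no rung between two reflected copies is a boundary edge. Thus (3.2) for $K$ implies (3.2) for $2K/3$, and so it holds for all $K>0$.

*Step 4: removing the surface term.* This step is close to an argument of [BK]. Choose $M\ge cL^2n$ disjoint translates $\Gamma_1,\dots,\Gamma_M$ of $\Gamma$, where $c$ depends on $\Gamma$. By (3.1), (3.2) and $|\partial S|\le3|S|$, for $\epsilon>0$,

$$\mathbb E_L\prod_k\big(1+\epsilon\mathbf 1\{\Gamma_k\text{ is all bad}\}\big)\le e^{C_KLn}\big(1+\epsilon e^{-(\alpha-3K)|\Gamma|}\big)^M .$$

By Jensen's inequality, the left side is at least $(1+\epsilon)^{M\mathbb P_L(\Gamma\text{ is all bad})}$. Take logarithms and divide by $M$. Then let $L\to\infty$, $\epsilon\to0$ and $K\to0$, in that order. ∎

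### 3.3 Consequences

Let $(x,i)$ denote the *cell* $\{x\}\times[iR,(i+1)R)$. Call it *marked* if $(y,[(i-1)R,(i+2)R))$ is bad for $y=x$ or for some neighbour $y$ of $x$.

A point in an unmarked cell lies on a *short* loop, meaning one with two segments. Indeed, during this time interval $x$ has links on only one edge $xy$, with some before the point and some after it, and $y$ has links on no other edge.

Given a set $\Gamma$ of marked cells, choose for each a bad pair responsible for it. There are at most $4^{|\Gamma|}$ choices, and each involves at least $|\Gamma|/4$ distinct pairs. At least a third of these have the same value of $i$ modulo $3$. Lemma 3.1 gives

$$\mathbb P(\text{all cells of }\Gamma\text{ are marked})\le\varrho^{|\Gamma|},\qquad\varrho=4e^{-\alpha/12}, \tag{3.3}$$

and $\varrho\to0$ as $N\to\infty$.

Each cell has five neighbours, so at most $14^k$ connected sets of $k$ cells contain a given cell. A loop that is not short stays within one cluster of marked cells. Hence, for large $N$, all loops are almost surely finite and

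$$\mathbb P\big((x,0)\text{ and }(y,0)\text{ are on the same loop}\big)\le Ce^{-c|x-y|}. \tag{3.4}$$

We include independent uniform loop colours in $\mathbb P$. Since the loops are finite, the torus expectations of cylinder functions converge to their expectations under $\mathbb P$.

## 4. The height function

Let $\gamma\ge1$ be an absolute constant, to be fixed in Section 6. From now on $N$ is large depending on $\gamma$.

We build a flow from the time-zero colours alone. The construction resembles minimum-weight decoding of topological codes [DKLP].

Fix a colour $c$. Give a site $x$ with $\sigma_x(0)=c$ the *charge* $+1$ if $x\in\mathsf A$ and $-1$ if $x\in\mathsf B$. All other sites have charge $0$.

Let $\mathcal L$ be the set of edges crossed, at any time, by loops of colour $c$ that meet time $0$. Every loop can be oriented upwards on $\mathsf A$ and downwards on $\mathsf B$, so it meets time $0$ equally often on the two sublattices. Thus every component of the graph with edge set $\mathcal L$, including every isolated site, is neutral.

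Call a finite connected edge set $K$ *dense* if $|K\cap\mathcal L|\ge|K|/5$.

**Lemma 4.1.** For $m\ge1$, the probability that a given site belongs to a dense set with at least $m$ edges is at most $e^{-\gamma m}$.

*Proof.* Fix a connected set $K$ of $k$ edges. If it is dense, one of two cases occurs.

In the first case, at least $k/10$ of its edges carry short loops of colour $c$ that meet time $0$. These loops are distinct, and each edge carries at most one short loop meeting time $0$. So this has probability at most $2^kN^{-k/10}$.

In the second case, at least $k/10$ of its edges are crossed by non-short loops that meet time $0$. Let $\Gamma$ be the union of the marked clusters containing these loops. Then $|\Gamma|\ge k/30$. Each of these clusters meets the layer $i=0$ and has a cell over a site of $K$. It can therefore be joined to $V(K)\times\{0\}$ by a vertical path with no more cells than the cluster itself.

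This gives a connected set of $l$ cells, with $k/2\le l\le2k+2|\Gamma|\le62|\Gamma|$, that contains a fixed cell. At least $l/62$ of its cells are marked. By (3.3), the probability is at most $\sum_{l\ge k/2}(28\varrho^{1/62})^l$.

Thus $\mathbb P(K\text{ is dense})\le\epsilon_N^k$ with $\epsilon_N\to0$. The number of connected $K$ with $k$ edges at a given site is at most exponential in $k$, with an absolute rate. Summing proves the lemma. ∎

**Local flows.** Give the edges auxiliary independent weights $U_e$, uniform on $[1,2]$. Let $\Lambda=\Lambda_m(e)$ be the graph induced on the sites within graph distance $m$ of $e$. Its *boundary sites* are those with a neighbour outside $\Lambda$.

Call a set $F$ of edges of $\Lambda$ *admissible* if every component of $(V(\Lambda),F)$ is neutral or contains a boundary site. The full edge set is admissible, and so is $\mathcal L\cap\Lambda$. For almost every $U$ there is a unique admissible set of least weight, and it is a forest.

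If $e$ belongs to a tree of this forest that has no boundary site, remove $e$ and let $j_c^m(e)$ be the charge of the part containing the $\mathsf A$-endpoint of $e$. Otherwise set $j_c^m(e)=0$. Put $j^m=\sum_cj_c^m$.

Then $j^m(e)$ is an integer with $|j^m(e)|\le Cm^2$, and it depends only on $\sigma(0)$ and $U$ in $\Lambda_m(e)$. The definition is covariant under all lattice symmetries. For a symmetry that exchanges the sublattices, the signs of the charges and the chosen side of the neutral tree both change, and these two changes cancel.

**Lemma 4.2.** The limit $j=\lim_mj^m$ exists almost surely. For almost every $U$, with constants independent of $U$,

$$\mathbb P\big(j^m(e)\ne j(e)\big)\le Ce^{-\gamma m},\qquad\|j^m(e)-j(e)\|\le Ce^{-\gamma m/3}. \tag{4.1}$$

At every site $x$, the Gauss law $\sum_{e\ni x}j(e)=1$ holds.

*Proof.* Fix $c$. Let $F,F'$ be the minimizers for two balls $\Lambda,\Lambda'$ and two weight fields $U,U'$. Let $K$ be a component of $F\cup F'\cup\mathcal L$. It is finite, because the components of $\mathcal L$ are finite by Lemma 4.1.

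Replacing $F\cap K$ by $\mathcal L\cap\Lambda\cap K$ preserves admissibility. Minimality therefore gives $|F\cap K|\le2|\mathcal L\cap K|$, and likewise for $F'$. Hence

$$\text{every component of }F\cup F'\cup\mathcal L\text{ is dense.} \tag{4.2}$$

Suppose that $U=U'$ and that $K$ lies in both balls and avoids their boundary sites. Then $F\cap K$ and $F'\cap K$ can be exchanged, so they are equal by uniqueness.

By Lemma 4.1, outside an event of probability $Ce^{-\gamma m}$, all balls $\Lambda_{m'}(e)$ with $m'\ge m$ and $e\ni x$ therefore produce the same neutral tree at $x$. This proves convergence and the first bound. Neutrality of the tree gives $\sum_{e\ni x}j_c(e)=\mathbf 1\{\sigma_x(0)=c\}$, and summing over $c$ gives the Gauss law. The second bound follows by summing $\|j^{k+1}(e)-j^k(e)\|\le Ck^2e^{-\gamma k/2}$ over $k\ge m$. ∎

**The height.** Define $h:\mathbb T\to\mathbb R$ by $h(0)=0$ and

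$$h(p+u_i)-h(p)=j(e)-\tfrac13, \tag{4.3}$$

where $e$ is the edge crossing the segment $[p,p+u_i]$. The Gauss law says that these increments sum to zero around every triangle, so $h$ is well defined. It satisfies $h(p+q)=h(p)+\tau_ph(q)$.

A tilde will denote the average over $U$. There is $w\in L^2$ with

$$h(p)-\tilde h(p)=\tau_pw-w. \tag{4.4}$$

To see this, take two weight fields $U,U'$. By (4.2) and Lemma 4.1, each component $K$ of the union of $\mathcal L$ and the two limiting forests is finite and dense. The difference of the two colour-$c$ flows, restricted to $K$, sums to zero at every site. So it is the increment of a function $\phi_K$ on $\mathbb T$ that vanishes outside the region enclosed by $K$ and satisfies $|\phi_K|\le4|K|^2$.

A set $K$ that encloses the origin lies within distance $C|K|$ of it. By Lemma 4.1, $\sum_{c,K}\phi_K(0)$ is therefore in $L^2$. Its average over $U'$ is the required $w$.

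**Averaged height differences.** Put $v=u_2-u_3$ and $z=-6u_1$. Let $\theta$ be the reflection in the mirror $v/2+\mathbb Ru_1$, and let $e_0$ be the edge crossing $[0,u_2]$. Then

$$\tilde h(v)=\tilde j(e_0)-\tilde j(\theta e_0).$$

Define

$$D_r=\frac1r\sum_{l=0}^{r-1}\big(\tilde h(lz+rv)-\tilde h(lz)\big)=\frac1r\sum_{k,l=0}^{r-1}\tau_{kv+lz}\tilde h(v). \tag{4.5}$$

Write $D_r(t)$ for the same function evaluated on $\sigma(t)$. It changes slowly in time.

**Lemma 4.3.** For $t\ge1$ and large $r$, $\ \|D_r(t)-D_r(0)\|^2\le Ct\,r^{-1/2}$.

*Proof.* Let $m=\lceil\log^2r\rceil$ and fix $U$. Let $f$ be the local function obtained from the last expression in (4.5) by replacing $\tilde j$ with $j^m$. By (4.1) and Jensen's inequality, it suffices to prove the bound for $f$, uniformly in $U$.

On the torus, $t\mapsto\langle f(0)f(t)\rangle$ is convex on $[0,\beta]$, with derivative $-\frac12\langle[f,[H,f]]\rangle$ at $0$. Passing to the limit gives

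$$\|f(t)-f(0)\|^2\le t\sum_e\omega(Y_e),\qquad\langle\sigma|Y_e|\sigma'\rangle=\langle\sigma|Q_e|\sigma'\rangle\big(f(\sigma)-f(\sigma')\big)^2 .$$

If $\sigma$ and $\sigma'$ differ only at the ends of $e$, then $|f(\sigma)-f(\sigma')|\le Cm^4/r$. Since $Q_e$ has nonnegative entries and norm one, $\|Y_e\|\le Cm^8/r^2$. At most $Cr^2$ of the $Y_e$ are nonzero.

Let $P_e$ project onto the configurations for which $j^m$ satisfies the Gauss law at all sites within distance $2m$ of $e$. By Lemma 4.2, $\omega(1-P_e)\le Cm^2e^{-\gamma m}$. By Cauchy–Schwarz, replacing every $Y_e$ by $P_eY_eP_e$ changes the sum by at most $Cm^9e^{-\gamma m/2}$.

Now let $\sigma,\sigma'$ be two such configurations that differ only at the ends of $e$. The difference of their flows $j^m$ is supported within distance $m$ of $e$ and sums to zero at every site. It is therefore the increment of a function $\phi$ supported within distance $Cm$ of $e$. The sum over $k$ in (4.5) telescopes, giving

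$$f(\sigma)-f(\sigma')=\frac1r\sum_l\big(\phi(lz+rv)-\phi(lz)\big).$$

Thus $P_eY_eP_e=0$ unless $e$ is within distance $Cm$ of one of $2r$ points. There are at most $Crm^2$ such edges, and they contribute at most $Cm^{10}/r$. ∎

## 5. Reflection positivity and decay in time

For a function $A$ of $\sigma(0)$, write $\overline A=T^{-1}\sum_{t=1}^TA(t)$.

**Proposition 5.1.** Let $\theta$ be the reflection in any mirror.

(a) If $F$ is a real cylinder function of sites on one side of the mirror, then $\mathbb E[F\,\theta F]\ge0$.

(b) There is an absolute constant $c_0>0$ such that the following holds for $T\ge T_0(N)$. Let $A$ be a real function of time-zero colours with $|A|\le1$. Suppose it depends only on sites on one side of the mirror within distance $c_0\log\log T$ of some fixed rung. Then

$$\|\overline{A-\theta A}\|\le(\log T)^{-2}.$$

The idea is to imitate a local observable by an operator on the mirror space $L^2(\nu)$. Call the two sides of the mirror left and right.

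### 5.1 Mirror operators

A *window* $J$ is a finite set of rungs of the mirror times a bounded time interval. Let $|J|$ be its total length. We have $L^2(\nu)=L^2(\nu_J)\otimes L^2(\nu_{J^c})$.

For real $\psi\in L^2(\nu_J)$, define the insertion

$$K(\psi)=\int\nu_J(d\eta)\,\psi(\eta)\prod_{(e,t,a,b)\in\eta}E^{ab}_{x(e)}(t),$$

where $x(e)$ is the left endpoint of $e$.

Let $\mathrm{Off}_J$ be the time-ordered exponential of $-\int_JQ_e(t)$. Inserting it switches off the rung terms of $H$ in $J$, and $\|\mathrm{Off}_J-1\|_*\le e^{N|J|}-1$. By the definition of the transfer operators, inserting

$$[\psi,\psi']:=\mathrm{Off}_J\cdot K(\psi)\cdot\theta K(\psi')$$

amounts to placing $|\psi\rangle\langle\psi'|\otimes1$ on the mirror.

A *mirror operator* $\kappa$ is a finite real linear combination of tensor products of such rank-one operators over disjoint windows. We write $[\kappa]$ for the corresponding insertion.

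For insertions $X,Y$ supported in a bounded space-time box $W$, write $X\equiv Y$ if, on all large tori, $\langle XV\rangle=\langle YV\rangle$ for every insertion $V$ supported outside $W$. Such relations can be multiplied when their boxes are disjoint.

**Lemma 5.2.** Let $G$ be a real cylinder function and let $\kappa$ be a self-adjoint mirror operator with $[\kappa]\equiv G+Y$. Then

$$\mathbb E\,G\le\sup\operatorname{spec}\kappa+\|Y\|_* .$$

*Proof.* Place $M\ge cL^2\beta$ disjoint translates of the box in the space-time torus, where $c$ depends on the box. For small $\epsilon>0$ we have $1+\epsilon G>0$, and

$$e^{M\langle\log(1+\epsilon G)\rangle}\le\Big\langle\prod_{k=1}^M(1+\epsilon G_k)\Big\rangle=\Big\langle\prod_{k=1}^M\big(1+\epsilon[\kappa_k]-\epsilon Y_k\big)\Big\rangle\le e^{\beta L}\big(\|1+\epsilon\kappa\|+\epsilon\|Y\|_*\big)^M .$$

The first inequality is Jensen's. For the last, expand according to the set of boxes in which $Y_k$ is chosen, and expand those $Y_k$ into elementary insertions. Each elementary insertion factorizes over the slabs. The other boxes place tensor products of copies of $1+\epsilon\kappa$ on the mirrors, so Lemma 2.1 applies to every term.

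For small $\epsilon$, $\|1+\epsilon\kappa\|=1+\epsilon\sup\operatorname{spec}\kappa$. Take logarithms and divide by $M$. Let $L\to\infty$ and then $\epsilon\to0$. ∎

### 5.2 Imitating local observables

**Lemma 5.3.** There is an absolute constant $b>1$ with the following property. Fix a rung, an integer $m\ge1$ and $s\in(0,1)$. Consider real functions $A$, with $|A|\le1$, of the colours at the left sites within distance $m$ of that rung. There are a window $J$ with time interval $[0,s]$ and vectors $\psi_A\in L^2(\nu_J)$ such that, for all such $A$ and $A'$,

$$[\psi_A,\psi_{A'}]\equiv A(0)\,\theta A'(0)+Y,\qquad\|Y\|_*\le s\,e^{Cb^m},\qquad\|\psi_A\|\le(e/s)^{Cb^m}.$$

The box of this relation has time interval $[0,s]$.

*Proof.* Let $\delta X=\sum_e[Q_e,X]$, where the sum is over edges with both ends on the left. A *word* is a product

$$\delta^{n_1}(B_1)\cdots\delta^{n_k}(B_k),$$

where each $B_i$ is a matrix unit at the left endpoint of a rung. Its *degree* is $\sum_i(n_i+1)$. The empty word is the identity.

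Say that an operator has *size* $(d,M)$ if it is a real linear combination of words of degree at most $d$, with absolute coefficient sum at most $M$. By the Leibniz rule, $\delta$ takes size $(d,M)$ to size $(d+1,dM)$.

*Step 1: $A$ is a combination of words.* For a left site $x$, let $G_x=\sum_yQ_{xy}$, where $y$ runs over the $d_x$ neighbours of $x$ that are on the left side. Direct computation gives

$$NG_x=\frac{d_x}N-\sum_{a,b}E_x^{ba}\,\delta(E_x^{ab}),\qquad\sum_yE_y^{ab}=N\sum_cE_x^{ca}G_xE_x^{bc}. \tag{5.1}$$

Let layer $n$ consist of the left sites at graph distance $n$ from the left endpoints of the rungs. For $x$ in layer $n$, subtract from the second formula the contributions of layer $n-1$. This gives $S_x^{ab}$, the sum of $E^{ab}_y$ over the neighbours $y$ of $x$ in layer $n+1$.

If $n$ is odd, there is just one such neighbour. If $n$ is even, each $y$ in layer $n+1$ has two neighbours $x,x'$ in layer $n$ and is their only common neighbour. Then, for $a\ne b$,

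$$E_y^{ab}=[S_x^{aa},S_{x'}^{ab}],\qquad E_y^{aa}=E_y^{ab}E_y^{ba}.$$

So each matrix unit in layer $n+1$ is a polynomial of degree at most $16$, with coefficient sum at most $C$, in nearby matrix units of earlier layers and their images under $\delta$. The sizes satisfy $d_{n+1}\le16(d_n+1)$ and $M_{n+1}\le C(d_nM_n)^{16}$. Hence $d_n\le32^n$ and $\log M_n\le C\,32^n$.

Expand $A$ in products of matrix units on its $O(m^2)$ sites. It follows that $A$ has size $(d,M)$ with

$$d\le b_0^m,\qquad\log M\le Cb_0^m,$$

where $b_0$ is absolute. The words involve only rungs within distance $Cm$ of the fixed rung.

*Step 2: imitating a word.* Let $J$ consist of all rungs within distance $Cm+d+2$ of the fixed rung, times $[0,s]$. Take a word of degree at most $d$, and divide $[0,s]$ into $k$ equal intervals. Let $\varphi_i$ be a probability density supported in the $i$-th interval with

$$\|\varphi_i^{(n_i)}\|_\infty\le(4d^2/s)^{n_i+1}.$$

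A convolution of $n_i+2$ uniform densities has this property. There is a vector $\psi$ with

$$K(\psi)=\prod_{i=1}^k\int(-1)^{n_i}\varphi_i^{(n_i)}(t)\,B_i(t)\,dt,\qquad\|\psi\|\le(4Nd^2/s)^d .$$

Namely, $\psi=N^k\prod_i(-1)^{n_i}\varphi_i^{(n_i)}(t_i)$ on the $k$-point configurations whose labels, in time order, are those of $B_1,\dots,B_k$, and $\psi=0$ elsewhere.

Let $X=\delta^n(B_i)$ with $n\le n_i$. In the presence of $\mathrm{Off}_J$, every rung touching the support of $X$ is switched off. Also, $X$ commutes with all matrices inserted on the right side or outside a sufficiently large box. Hence, inside the expectation,

$$\tfrac d{dt}X(t)=(\delta X)(t),$$

as long as $t\in[0,s]$ does not cross the time of another factor of the word.

Integration by parts therefore replaces $K(\psi)$ by $\prod_i\int\varphi_i(t)\,(\delta^{n_i}B_i)(t)\,dt$. Now move the factors to time $0$, one after another, starting with the first. This leaves the word inserted at time $0$, plus an error. Since

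$$\|\delta^nB_i\|_*\le(6N)^nn!,$$

the error has $*$-norm at most $s\,d\,(6Nd)^d$.

Define $\psi_A$ by summing over the words in $A$, and treat $\theta K(\psi_{A'})$ in the same way. Finally replace $\mathrm{Off}_J$ by $1$, using $|J|\le Cb_0^ms$ to bound the additional error. The stated estimates follow with an absolute $b>b_0$. ∎

### 5.3 Proof of Proposition 5.1

(a) Write $F=\sum_\alpha\lambda_\alpha\prod_iA_{\alpha,i}(t_i)$, with finitely many distinct times $t_i$ and $|A_{\alpha,i}|\le1$. For small $s$, apply Lemma 5.3 in the disjoint intervals $[t_i,t_i+s]$. Put

$$\psi=\sum_\alpha\lambda_\alpha\bigotimes_i\psi_{A_{\alpha,i}},\qquad\kappa=-|\psi\rangle\langle\psi|\le0 .$$

Then $[\kappa]\equiv-F\,\theta F+Y$, where $\|Y\|_*\to0$ as $s\to0$. Lemma 5.2 gives the claim.

(b) Let $m$ be as in Lemma 5.3 for $A$, and let $O=A-\theta A$. Let $B_t$ be the antisymmetric operator $|\psi_A\rangle\langle\psi_1|-|\psi_1\rangle\langle\psi_A|$, placed in the window shifted to $[t,t+s]$. Here $\psi_1$ corresponds to the constant function $1$.

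The $B_t$ commute, and the square of a real antisymmetric operator is negative semidefinite. Therefore

$$\kappa:=T^{-2}\sum_{t\ne t'}B_tB_{t'}=T^{-2}\Big[\Big(\sum_tB_t\Big)^2-\sum_tB_t^2\Big]\le\frac{\|B_1\|^2}T .$$

By Lemma 5.3 and $\|O\|_*\le N^{Cm^2}$, we have $[\kappa]\equiv T^{-2}\sum_{t\ne t'}O(t)O(t')+Y$ with $\|Y\|_*\le s\,e^{Cb^m}$. Apply Lemma 5.2 and add the diagonal terms:

$$\|\overline O\|^2\le\frac4T+\frac{(e/s)^{Cb^m}}T+s\,e^{Cb^m}.$$

Choose the absolute constant $c_0$ so that $b^m\le(\log T)^{1/4}$ for large $T$, and take $s=e^{-\sqrt{\log T}}$. For $T\ge T_0(N)$, the right side is at most $(\log T)^{-4}$. ∎

## 6. The height has bounded variance

Return to $v=u_2-u_3$ and $z=-6u_1$, and put $v'=u_3-u_1$. The vectors $v,v'$ generate $\mathbb K$ and are normal to the mirrors parallel to $u_1,u_2$ respectively. We shall use

$$z=2v+4v'=3v'+3u_2 . \tag{6.1}$$

The next lemma uses only symmetry and Proposition 5.1(a). Reflections in oblique directions are used for a related purpose in [AD].

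**Lemma 6.1.** Let $\theta$ be the reflection in a mirror parallel to $u_1$. Let $A$ be a real cylinder function with $\theta A=-A$, depending only on sites within Euclidean distance $m\in\mathbb N$ of the mirror.

(a) If $p_i=k_iv+l_iu_1$ for $1\le i\le r$, with distinct integers $k_i$ and arbitrary integers $l_i$, then $\|\sum_i\tau_{p_i}A\|^2\le10\,m\,r\,\|A\|^2$.

(b) $\|A\|\le40\,m\,\|(1-\tau_{2v})A\|$.

(c) If moreover $A$ depends only on sites within distance $m$ of the origin, then

$$\Big\|\frac1r\sum_{k,l=0}^{r-1}\tau_{kv+lz}A\Big\|\le Cm^2\|A\|.$$

*Proof.* (a) The map $\theta_k=\tau_{kv}\theta$ is the reflection in the mirror shifted by $kv/2$. For $|k|>2m$, the function $A$ lives on one side of that mirror, so

$$c_k:=\mathbb E[A\,\tau_{kv}A]=-\mathbb E[A\,\theta_kA]\le0 .$$

On the other hand, $\sum_{|k|<M}(1-|k|/M)c_k\ge0$ for every $M$. Letting $M\to\infty$ gives $\sum_{|k|>2m}|c_k|\le(4m+1)c_0$.

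For $|k|>2m$, Cauchy–Schwarz for the positive form $\mathbb E[F\,\theta_kF']$ gives $|\mathbb E[A\,\tau_{kv+lu_1}A]|\le|c_k|$ for all $l$. Hence

$$\sum_k\sup_l\big|\mathbb E[A\,\tau_{kv+lu_1}A]\big|\le2(4m+1)c_0\le10\,m\,\|A\|^2,$$

which implies (a).

(b) By (a), the average of $\tau_{2kv}A$ over $0\le k<40m$ has norm at most $\|A\|/2$. It differs from $A$ by at most $20m\|(1-\tau_{2v})A\|$ in norm.

(c) Let $S=\sum_{l<r}\tau_{lz}A$, and let $\theta'$ be the reflection in $\mathbb Ru_2$. Write

$$(1-\tau_{v'})A=(A-\theta'A)+(\theta'A-\tau_{v'}A).$$

The two terms are odd under the reflections $\theta'$ and $\tau_{v'}\theta'$ respectively. Since $lz=3lv'+3lu_2$, part (a) in this second direction gives

$$\|(1-\tau_{v'})S\|\le C\sqrt{mr}\,\|A\|.$$

Also $\|(1-\tau_z)S\|\le2\|A\|$, by telescoping. As $2v=z-4v'$, we obtain $\|(1-\tau_{2v})S\|\le C\sqrt{mr}\,\|A\|$.

The function $S$ is odd under $\theta$ and lives within distance $m$ of its mirror. Part (b) gives $\|S\|\le Cm^{3/2}\sqrt r\,\|A\|$. Applying (a) to $S$ finishes the proof. ∎

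**Proposition 6.2.** $\ \sup_{p\in\mathbb T}\|h(p)\|<\infty$.

*Proof. Step 1: $\|D_r\|\le C/\log r$.* Write $\tilde h(v)=\sum_{m\ge1}\Delta_m$, where the $m$-th partial sum is $\tilde j^m(e_0)-\tilde j^m(\theta e_0)$. Each $\Delta_m$ is odd under $\theta$. It depends only on sites whose distance from the origin is at most an absolute constant times $m$. By (4.1),

$$|\Delta_m|\le Cm^2,\qquad\|\Delta_m\|\le Ce^{-\gamma m/3}.$$

Take $T=\lfloor r^{1/4}\rfloor$. Lemma 4.3 gives $\|D_r-\overline{D_r}\|\le Cr^{-1/8}$. Lemma 6.1(c), applied to the cylinder functions $\overline{\Delta_m}$, gives

$$\|\overline{D_r}\|\le C\sum_mm^2\|\overline{\Delta_m}\|. \tag{6.2}$$

Write $\tau_{2v}=\theta''\theta'$ as a product of reflections in two parallel mirrors. Choose them at distance of order $m$ from the origin, so that $\Delta_m$ lies on one side of the first and $\theta'\Delta_m$ lies on one side of the second. Then

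$$(1-\tau_{2v})\Delta_m=(1-\theta')\Delta_m+(1-\theta'')\theta'\Delta_m .$$

There is an absolute $c_1>0$ such that Proposition 5.1(b) applies to both terms, after normalization, whenever $m\le m_0:=c_1\log\log T$. Together with Lemma 6.1(b), this gives

$$\|\overline{\Delta_m}\|\le Cm^3(\log T)^{-2}\qquad(m\le m_0).$$

For $m>m_0$ use $\|\overline{\Delta_m}\|\le\|\Delta_m\|$. Then (6.2) becomes

$$\|\overline{D_r}\|\le Cm_0^6(\log T)^{-2}+Cm_0^2(\log T)^{-\gamma c_1/3}.$$

Now fix $\gamma=\max(1,6/c_1)$. The constant $c_1$ does not depend on $N$ or $\gamma$, so this choice is not circular. It determines $N_0$ through Lemma 4.1. We conclude that $\|D_r\|\le C/\log r$ for large $r$.

*Step 2: spectral measures.* Consider the unitary action of $\mathbb K$ on $L^2$. Use coordinates $k=(k_1,k_2)\in(-\pi,\pi]^2$ dual to $v,v'$. Let $\mu_1,\mu_2$ be the spectral measures of $\tilde h(v),\tilde h(v')$.

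If $|k|_\infty\le1/(10r)$, then by (6.1) all phases in the double sum (4.5) are at most $0.7$ in absolute value. Hence

$$r^2\mu_1\big(|k|_\infty\le1/(10r)\big)\le4\|D_r\|^2\le C(\log r)^{-2}.$$

The same holds for $\mu_2$ by rotation symmetry. These bounds are summable over $r=2^n$. So $\mu_1$ and $\mu_2$ have no atom at $0$, and

$$\int|k|^{-2}\,d(\mu_1+\mu_2)<\infty .$$

For $p\in\mathbb K$ we have $(\tau_v-1)\tilde h(p)=(\tau_p-1)\tilde h(v)$, and likewise with $v'$. Away from $0$, the spectral measure of $\tilde h(p)$ is therefore at most $C|k|^{-2}(\mu_1+\mu_2)$, uniformly in $p$. It has no atom at $0$, because $\tilde h(p)$ is a finite signed sum of translates of $\tilde h(v)$ and $\tilde h(v')$.

Thus $\|\tilde h(p)\|$ is bounded on $\mathbb K$. Since $\mathbb K$ has finite index, it is bounded on $\mathbb T$. Equation (4.4) transfers the bound to $h$. ∎

## 7. Proof of the theorem

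**An eigenfunction of translations.** By Proposition 6.2, the averages of $-h(q)$ over growing boxes have a weak subsequential limit $g\in L^2$. The identity $h(p+q)=h(p)+\tau_ph(q)$ gives

$$h(p)=\tau_pg-g .$$

Put $\Psi=e^{2\pi ig}$. Since $h(u_i)\in\mathbb Z-\frac13$ by (4.3),

$$|\Psi|=1,\qquad\chi(p)\,\tau_p\Psi=\Psi\quad(p\in\mathbb T). \tag{7.1}$$

Given $\epsilon>0$, choose a local function $f$ of $(\sigma(0),U)$ with $|f|\le1$ and $\|f-\Psi\|\le\epsilon$. By (7.1), $\|\mathsf M_n(f)-\Psi\|\le\epsilon$ for all $n$. Independence of the weights gives $\|\mathsf M_n(f-\tilde f)\|\to0$. As $\epsilon$ is arbitrary, $\Psi$ is a function of $\sigma(0)$ alone. We may therefore take $f$ to be a local diagonal operator.

**An invariant order parameter.** Fix a link configuration on the torus and insert a product of single-site matrices at time $0$. This multiplies the weight by a product over loops. The factor of a loop is the normalized trace of the ordered product of the matrices on it, some of them transposed.

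This multiplier is SU($N$)-invariant, because each $Q_e$ commutes with SU($N$). It also factorizes over two sets of sites that no loop joins.

Let $O$ be the Haar average of $f$ over SU($N$). Then $O$ is local and invariant, with $\|O\|\le1$. The operators $X=f-O$ and $X^*$ have multiplier zero in every configuration. Hence

$$|\omega(X^*\tau_pX)|\le C_X\,\mathbb P(\text{a loop joins the two supports}),$$

which tends to $0$ as $p\to\infty$ by (3.4). The same holds with $X$ and $X^*$ exchanged.

Let $\Omega$ be the cyclic vector in the GNS representation of $\omega$. Identify $L^2(\sigma(0))$ with the closure of the diagonal operators applied to $\Omega$. We have shown that

$$\limsup_{n\to\infty}\|\mathsf M_n(O)\Omega-\Psi\|\le\epsilon .$$

Since $\|\Psi\|=1$, this proves part 3.

**The three states.** Let $\epsilon\to0$, and let $n\to\infty$ sufficiently fast. The contractions $\mathsf M_n(O)$ then asymptotically commute with every local operator, and they and their adjoints converge on $\Omega$. So they converge strongly to an element $\mathcal Z$ of the centre of the GNS von Neumann algebra, with $\mathcal Z\Omega=\Psi$. The operators $\mathsf M_n(f)$ have the same limit, so $\mathcal Z$ acts on $L^2(\sigma(0))$ as multiplication by $\Psi$.

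The vector $\Omega$ is separating for the centre. By (7.1), $\mathcal Z$ is therefore unitary and satisfies $\chi(p)\tau_p\mathcal Z=\mathcal Z$. It is SU($N$)-invariant, being a limit of invariant operators.

Let $P_0,P_1,P_2$ be the spectral projections of $\mathcal Z$ for the arcs $\arg\in[2\pi k/3,2\pi(k+1)/3)$. Translation by $u_1$ permutes them cyclically, so $\langle\Omega,P_k\Omega\rangle=\frac13$. Define

$$\omega_k(A)=3\langle\Omega,P_kA\,\Omega\rangle .$$

These states are mutually disjoint, $\mathbb K$-invariant and SU($N$)-invariant, and their average is $\omega$. They are ground states, since ground states form a face of the state space [BrR, §5.3.3]. This proves part 1 and the invariance in part 2.

**Spin correlations.** Along a subsequence, $\Psi$ is an almost sure limit of spatial averages. It is therefore unchanged when finitely many loops, all of them finite, are recoloured. By Kolmogorov's zero–one law, $\Psi$ is almost surely a function of the links alone. Conditioning on it leaves the loop colours independent and uniform, so

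$$0\le\omega_k\Big(\sum_aE_x^{aa}E_y^{aa}\Big)-\frac1N\le3\,\mathbb P\big((x,0)\text{ and }(y,0)\text{ are on the same loop}\big).$$

For $x\ne y$, the map $(A,B)\mapsto\omega_k(A_xB_y)$ is an SU($N$)-invariant bilinear form on traceless matrices. Such a form is unique up to a scalar, and the displayed quantity determines that scalar. The exponential decay in part 2 now follows from (3.4). ∎
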